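\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,booktabs,stmaryrd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\re}{Re}
\newcommand{\iin}[1]{\llbracket #1 \rrbracket}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bB}{\mathbf{B}}\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}\newcommand{\bE}{\mathbf{E}}\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}\newcommand{\bI}{\mathbf{I}}\newcommand{\bJ}{\mathbf{J}}
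\newcommand{\bL}{\mathbf{L}}\newcommand{\bM}{\mathbf{M}}\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}\newcommand{\bU}{\mathbf{U}}\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\ba}{\mathbf{a}}\newcommand{\bb}{\mathbf{b}}\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bg}{\mathbf{g}}\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}\newcommand{\bq}{\mathbf{q}}\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}\newcommand{\bw}{\mathbf{w}}\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\bxi}{\bm{\xi}}\newcommand{\bPi}{\bm{\Pi}}\newcommand{\brho}{\bm{\rho}}

\title{Limits of semidefinite formulations for conic polynomial constraints in one and two variables}
\author{Claude}
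\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sum of squares matrices give an exact semidefinite formulation of a polynomial matrix inequality in one variable.
In two variables there is no exact formulation, but one could hope for formulations whose size is polynomial in the number of digits of accuracy.
We show that these do not exist.
For quadratic matrices of side dimension $30$ in two variables, every semidefinite formulation with accuracy $\eps$ has size at least a fixed power of $1/\eps$, whether or not it is built from squares.
This gives a dichotomy for all compact semialgebraic domains: logarithmic size suffices in dimension at most one, and a power of $1/\eps$ is necessary otherwise.
A power of $1/\eps$ is also necessary in a single variable, for a fixed semidefinite representable cone, and for separable quantum states in which one party is a single qubit.
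\end{abstract}

\section{Introduction}
\label{sec:introduction}

Many optimization models require a vector of polynomials to lie in a convex cone at every point of a domain.
Kapelevich, Coey and Vielma \cite{KCV} study \emph{sum of squares} (\emph{SOS}) restrictions of such constraints for the positive semidefinite (PSD), second order and $\ell_1$-norm cones, and compare formulations by their size and their conservatism.
In this paper we ask how much size it takes to make the conservatism at most $\eps$, when any semidefinite programming (SDP) formulation is allowed.

Conic sets with no exact formulation of a given type often have very small approximate ones.
The second order cone has linear formulations whose size is logarithmic in $1/\eps$ \cite{BTN}, and the exponential and relative entropy cones have similarly small SDP formulations \cite{FSP}.
For numerical purposes these are as good as exact.
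Polynomials in one or two variables are the natural place to look for an analogue.
We prove that there is none, for three related constraints.

The first is the \emph{polynomial matrix inequality}.
Here we determine exactly which compact semialgebraic domains admit formulations of polylogarithmic size, for every fixed side dimension $m \geq 30$ and every fixed even degree at least two.
They are the domains of dimension at most one.
The second is a constraint in a \emph{single variable}, in which the PSD cone is replaced by a fixed projection of it.
The third is \emph{separability} of a quantum state shared between one qubit and a system of fixed dimension.

Scheiderer \cite{Scheiderer} proved that cones of nonnegative polynomials on sets of dimension at least two have no exact SDP formulation once the degree is large, and Fawzi \cite{Fawzi} proved the analogous statement for separable states.
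Their arguments expand a certificate around a point where it is smooth.
They give no control over the scale on which it is smooth, and small formulations such as those in \cite{BTN} do oscillate on exponentially fine scales.
Lower bounds for approximate formulations were obtained by Lee, Raghavendra and Steurer \cite{LRS}, and for separable states by Harrow, Natarajan and Wu \cite{HNW} and by Gharibian, Hecht and Rudolph \cite{GHR}.
Those bounds grow with the dimension, and for a fixed convex set they stay bounded as $\eps \to 0$.
Polynomial convergence rates are known for particular SOS hierarchies \cite{FangFawzi}, and matching upper and lower rates were recently announced by Blomenhofer et al.\ \cite{Blomenhofer} and by Zeiss and Berta \cite{ZeissBerta}.
We are not aware of an earlier power lower bound that applies to all formulations in one or two variables, or with a qubit.

The rest of this section fixes our model of a formulation.
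In Section~\ref{sec:results} we state the results for the three constraints.
In Section~\ref{sec:quaternion} we introduce a family of $8 \times 8$ quadratic matrices and show that it has no small SOS description in any basis of functions.
In Section~\ref{sec:general} we reduce arbitrary formulations to that case.
Section~\ref{sec:proofs} derives the three theorems, and we conclude in Section~\ref{sec:conclusions}.

We write $\bbS^m$ and $\bbS^m_+$ for the real symmetric and PSD matrices of side dimension $m$, with inner product $\langle \bA, \bB \rangle = \tr(\bA^\top \bB)$.
The Euclidean and spectral norms are $\Vert \cdot \Vert$ and the Frobenius norm is $\Vert \cdot \Vert_F$.
For a polynomial vector or matrix, $\Vert \cdot \Vert_\infty$ is the largest absolute value of a monomial coefficient.
The integers from $a$ to $b$ are $\iin{a..b}$, the standard unit vectors are $\be_i$, and $\partial_\bh$ is the derivative in direction $\bh$.
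Constants in $\cO(\cdot)$ and $\Omega(\cdot)$ are absolute in Sections~\ref{sec:quaternion} and~\ref{sec:general}.
Elsewhere they may depend on the domain, the degree and the cone.

\subsection{Approximate formulations and PSD factorizations}
\label{sec:background}

A convex set $C$ has a \emph{formulation of size $r$} if there are affine maps $\mathcal{A}$, with values in $\bbS^r$, and $\mathcal{E}$ such that:
\begin{align}
C = \{ \bq : \exists \bw, \ \mathcal{A}(\bq, \bw) \succeq 0, \ \mathcal{E}(\bq, \bw) = 0 \}.
\end{align}
Auxiliary variables and equalities are not counted, and the coefficients are arbitrary real numbers.
A model with several PSD blocks has size equal to the sum of their side dimensions.
Models that use linear inequalities, second order cones or the SOS cones of \cite{KCV} are covered through the SDP descriptions of those cones.

Let $K$ be a closed convex cone with a fixed interior point $\be$, which is the identity matrix when $K = \bbS^m_+$.
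Let $D \subseteq \bbR^n$ be compact.
We write $P_{2d}(K, D)$ for the cone of polynomial vectors $\bq$ of degree at most $2d$ with $\bq(\bx) \in K$ for all $\bx \in D$.
A set $C$ of polynomial vectors of degree at most $2d$ is \emph{$\eps$-accurate} if, whenever $\Vert \bq \Vert_\infty \leq 1$:
\begin{align}
\bq - \eps \be \in P_{2d}(K, D)
\ \Longrightarrow \ \bq \in C
\ \Longrightarrow \ \bq + \eps \be \in P_{2d}(K, D).
\label{eq:accurate}
\end{align}
This includes both restrictions and relaxations of the constraint.

We use two standard facts, due to Gouveia, Parrilo and Thomas \cite{GPT} and, in a slightly different form, to Bri\"et, Dadush and Pokutta \cite{BDP}.

\begin{lemma}
\label{lem:factor}
Let $C \neq \emptyset$ have a formulation of size $r$.
To each affine function $f$ that is nonnegative on $C$ and each $\bq \in C$ one can assign matrices $\bA_f, \bB_\bq \in \bbS^{r+1}_+$ so that $f(\bq) = \langle \bA_f, \bB_\bq \rangle$.
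\end{lemma}

\begin{proof}
Restrict $(\bq, \bw)$ to the affine hull of the feasible set, and compress $\mathcal{A}$ to the range of a feasible matrix of largest rank.
The constraint is now strictly feasible.
By SDP duality, $f = \langle \bA, \mathcal{A} \rangle + \mu$ on the affine hull, for some $\bA \succeq 0$ and $\mu \geq 0$.
Take $\bA_f = \bA \oplus \mu$ and $\bB_\bq = \mathcal{A}(\bq, \bw) \oplus 1$ for any feasible $\bw$, and pad with zeros.
\end{proof}

\begin{lemma}
\label{lem:rescale}
Let $\bA_i, \bB_j \in \bbS^R_+$ be finite families with $\langle \bA_i, \bB_j \rangle \leq \mu$ for all $i, j$.
There are families in $\bbS^R_+$ with the same inner products that satisfy $\tr \bA_i \leq \mu$ and $\tr \bB_j \leq R$.
\end{lemma}

\begin{proof}
Compress all matrices to the range of $\sum_j \bB_j$, and let $\bar\bB$ maximize the determinant over the convex hull of the $\bB_j$.
Replace $\bB_j$ by $\bar\bB^{-1/2} \bB_j \bar\bB^{-1/2}$ and $\bA_i$ by $\bar\bB^{1/2} \bA_i \bar\bB^{1/2}$, so that the maximizer becomes $\bI$.
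Optimality gives $\tr(\bB_j - \bI) \leq 0$.
Also $\tr \bA_i = \langle \bA_i, \bI \rangle \leq \mu$, because $\bI$ is a convex combination of the $\bB_j$.
Finally, pad with zeros.
\end{proof}

\section{Size bounds for three conic constraints}
\label{sec:results}

The first constraint asks a symmetric polynomial matrix of side dimension $m$ and degree at most $2d$ to satisfy:
\begin{align}
\bQ(\bx) \succeq 0 \quad \forall \bx \in D.
\label{eq:pmi}
\end{align}
This is the basic constraint of robust semidefinite programming \cite{SchererHol}.
If $D = \bbR$, it holds exactly when $\bQ$ is an SOS matrix, that is, $\bQ = \bG^\top \bG$ for a polynomial matrix $\bG$ \cite{CLR}.
If $D = [-1, 1]$, it holds exactly when:
\begin{align}
\bQ(t) = \bS_0(t) + (1 - t^2) \bS_1(t),
\label{eq:lukacs}
\end{align}
where $\bS_0$ and $\bS_1$ are SOS matrices of degrees at most $2d$ and $2d - 2$ \cite[Theorem 2.5]{DetteStudden}.
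This is an exact formulation of size $m(2d+1)$.
Our main result describes what happens on other domains.

\begin{theorem}
\label{thm:pmi}
Let $D \subseteq \bbR^n$ be a nonempty compact semialgebraic set, and let $m \geq 30$ and $d \geq 1$.
Let $r(\eps)$ be the smallest size of a formulation of an $\eps$-accurate set for $P_{2d}(\bbS^m_+, D)$.
As $\eps \to 0$:
\begin{enumerate}
\item[(i)] if $\dim D \leq 1$, then $r(\eps) = \cO(\log(1/\eps))$;
\item[(ii)] if $\dim D \geq 2$, then $r(\eps) = \Omega(\eps^{-1/528})$ and $r(\eps) = \cO(\eps^{-n})$.
\end{enumerate}
\end{theorem}

The upper bounds are elementary, and the content of the theorem is the lower bound.
On the square $[0,1]^2$ one can do better than $\cO(\eps^{-2})$ by imposing \eqref{eq:lukacs} on parallel segments at distance $h$ from each other.
Linear interpolation between neighboring segments has error $\cO(h^2)$, so size $\cO(\eps^{-1/2})$ suffices.
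By Theorem~\ref{thm:pmi}, this simple discretization is optimal up to the value of the exponent.

The second constraint involves only one variable:
\begin{align}
\bq(t) \in K \quad \forall t \in [0, 1].
\label{eq:curve}
\end{align}
If $K$ is given by a linear matrix inequality without auxiliary variables, then \eqref{eq:lukacs} yields an exact formulation.
Auxiliary variables change the picture, because they may depend on $t$.
Consider the cone of univariate quadratic SOS matrices:
\begin{align}
K_\star = \{ (\bQ_0, \bQ_1, \bQ_2) \in (\bbS^{30})^3 : \bQ_0 + s \bQ_1 + s^2 \bQ_2 \succeq 0 \ \forall s \in \bbR \},
\end{align}
with interior point $\be = (\bI, \mathbf{0}, \bI)$.
This is one of the SOS-PSD cones of \cite{KCV}, and it is a linear image of $\bbS^{60}_+$.

\begin{theorem}
\label{thm:curve}
Every formulation of an $\eps$-accurate set for $P_2(K_\star, [0,1])$ has size $\Omega(\eps^{-1/528})$.
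\end{theorem}

So no general recipe turns an SDP formulation of a cone into a compact and accurate formulation of its polynomial version, even for quadratics in one variable.

The third constraint is membership in the set of separable states:
\begin{align}
\Sep(2, k) = \operatorname{conv} \{ \bu \bu^\ast : \bu = \bp \otimes \bv, \ \bp \in \bbC^2, \ \bv \in \bbC^k, \ \Vert \bu \Vert = 1 \}.
\end{align}
The pure states of a qubit form a two-dimensional sphere.
Replacing this sphere by an inscribed polytope with $\cO(1/\eps)$ vertices gives, for fixed $k$, an approximation with error $\eps$ and size $\cO(1/\eps)$.

\begin{theorem}
\label{thm:sep}
Let $C$ be a set of Hermitian matrices whose Hausdorff distance from $\Sep(2, 60)$ in the trace norm is at most $\eps$.
Every formulation of $C$ has size $\Omega(\eps^{-1/1056})$.
\end{theorem}

Table~\ref{tab:sizes} collects these bounds.
We have chosen short proofs over better exponents and smaller matrices.

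\begin{table}[!htb]
\centering
\begin{tabular}{llll}
\toprule
constraint & domain & sufficient size & necessary size \\
\midrule
$\bQ(t) \succeq 0$ & interval & $\cO(1)$ & - \\
$\bQ(\bx) \succeq 0$ & curve & $\cO(\log(1/\eps))$ & - \\
$\bQ(\bx) \succeq 0$, $m \geq 30$ & square & $\cO(\eps^{-1/2})$ & $\Omega(\eps^{-1/528})$ \\
$\bq(t) \in K_\star$ & interval & $\cO(\eps^{-1/2})$ & $\Omega(\eps^{-1/528})$ \\
$\brho \in \Sep(2, 60)$ & - & $\cO(\eps^{-1})$ & $\Omega(\eps^{-1/1056})$ \\
\bottomrule
\end{tabular}
\caption{Size of formulations with accuracy $\eps$, for fixed degree and side dimension.}
\label{tab:sizes}
\end{table}

\section{A hard family of matrices from the quaternions}
\label{sec:quaternion}

Let $\bJ_1, \bJ_2 \in \bbR^{4 \times 4}$ represent left multiplication by two orthogonal imaginary unit quaternions.
Thus $\bJ_i^\top = -\bJ_i$, $\bJ_i^2 = -\bI_4$ and $\bJ_1 \bJ_2 = -\bJ_2 \bJ_1$.
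For $\bxi \in \bbR^2$ define:
\begin{align}
\bL(\bxi) = \begin{bmatrix} \xi_1 \bI_4 + \bJ_1 \\ \xi_2 \bI_4 + \bJ_2 \end{bmatrix},
\qquad
\bM(\bxi) = (\Vert \bxi \Vert^2 + 2) \bI_8 - \bL(\bxi) \bL(\bxi)^\top .
\end{align}
Since $\bL^\top \bL = (\Vert \bxi \Vert^2 + 2) \bI_4$, we have $\bM \succeq 0$ and $\bM \bL = \mathbf{0}$ everywhere.
The matrix $\bL$ is the real form of the example by which Ojanguren and Sridharan \cite{OS} constructed a nonfree projective module over a quaternion polynomial ring; see also Parimala \cite{Parimala}.
The matrix $\bM$ is closely related to the positive map of Robertson \cite{Robertson}.

As in \cite{Scheiderer}, we use translated and rescaled copies of one example.
For $\delta \in (0, 1]$ and $\ba \in [0,1]^2$, let:
\begin{align}
\bL_\ba(\bx) = \delta \, \bL((\bx - \ba)/\delta),
\qquad
\bM_\ba(\bx) = \delta^2 \, \bM((\bx - \ba)/\delta).
\end{align}
These polynomials in $\bx$ have coefficients $\cO(1)$, uniformly in $\delta$ and $\ba$.
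They satisfy:
\begin{align}
\bM_\ba(\bx) \succeq 0, \qquad \bM_\ba(\bx) \bL_\ba(\bx) = \mathbf{0}, \qquad \tr \bM_\ba(\ba) = 8 \delta^2 .
\label{eq:family}
\end{align}

If $\bM = \bG^\top \bG$ were an SOS matrix, then $\bG$ would be affine with $\bG \bL = \mathbf{0}$.
The next lemma excludes this in a quantitative way.
Let $\Xi = \{ \mathbf{0}, \pm \be_1, \pm \be_2, \be_1 + \be_2 \} \subset \bbR^2$.

\begin{lemma}
\label{lem:syzygy}
Let $\bG(\bxi)$ be an affine matrix function with eight columns and any number of rows. Then:
\begin{align}
\Vert \bG(\mathbf{0}) \Vert_F^2 = \cO \bigl( \textstyle\sum_{\bxi \in \Xi} \Vert \bG(\bxi) \bL(\bxi) \Vert_F^2 \bigr).
\label{eq:syzygy}
\end{align}
\end{lemma}

\begin{proof}
Both sides are sums over rows, so consider one row $\bg = [\bg_1 \ \bg_2]$, with two blocks of length four.
Such rows form a space of dimension $24$.
It is therefore enough to show that $\bg = \mathbf{0}$ when the right side vanishes.
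A quadratic that vanishes on $\Xi$ is zero, so in that case:
\begin{align*}
\bg_1(\bxi) (\xi_1 \bI_4 + \bJ_1) + \bg_2(\bxi) (\xi_2 \bI_4 + \bJ_2) = \mathbf{0} \quad \forall \bxi .
\end{align*}
The quadratic terms give $\bg_1 = \xi_2 \bp + \bp_1$ and $\bg_2 = -\xi_1 \bp + \bp_2$ for constant rows $\bp, \bp_1, \bp_2$.
The linear terms give $\bp_1 = \bp \bJ_2$ and $\bp_2 = -\bp \bJ_1$.
The constant term is then $-2 \bp \bJ_1 \bJ_2 = \mathbf{0}$, so $\bp = \mathbf{0}$ and $\bg = \mathbf{0}$.
\end{proof}

\subsection{Resolvents of polynomial matrices}
\label{sec:resolvent}

To apply Lemma~\ref{lem:syzygy} we need a factor that is nearly affine on the scale $\delta$.
We will build it from the resolvent $(\bI + \bP)^{-1}$ of a PSD polynomial matrix $\bP$.
The following estimate is an instance of the familiar principle that a bounded function of low algebraic complexity has moderate derivatives at most points \cite{YomdinComte}.
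Its essential feature is that it does not depend on the size of the coefficients of $\bP$.
Let $H_k \subset \bbR^k$ consist of the vectors $\be_i$ and $\be_i + \be_j$ with $i \neq j$.

\begin{lemma}
\label{lem:resolvent}
Let $\bP$ be a symmetric polynomial matrix of side dimension $s$ and degree at most five in $k \leq 8$ variables, which is PSD on $[0,1]^k$.
Put $\bPi = (\bI + \bP)^{-1}$ and $\ell = 10^{-6} s^{-3}$.
There is a set of points $\bu$ of volume at least $9/10$ such that, for all $\bh \in H_k$ and $\vert t \vert \leq \ell$:
\begin{align}
\bu + t \bh \in [0,1]^k, \qquad \Vert \partial_\bh^2 \bPi(\bu + t \bh) \Vert \leq s \ell^{-2} = \cO(s^7).
\end{align}
\end{lemma}

\begin{proof}
Fix $\bh \in H_k$ and a line $t \mapsto \bu + t \bh$, and consider the interval of $t$ on which the line is in the cube.
On this interval an entry $f$ of $\bPi$ satisfies $\vert f \vert \leq 1$.
By Cramer's rule it is a quotient of polynomials of degree at most $5s$, with positive denominator.
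Each of the equations $f'' = \pm \ell^{-2}$ therefore has at most $15 s$ solutions or holds identically.
Hence the set where $\vert f'' \vert > \ell^{-2}$ is a union of at most $31 s$ intervals, and $f''$ has constant sign on each.
If one of them has midpoint $t$ and length $2b$, then:
\begin{align*}
b^2 \ell^{-2} \leq \vert f(t + b) - 2 f(t) + f(t - b) \vert \leq 4,
\end{align*}
so its length is at most $4 \ell$.

Discard all $t$ within distance $\ell$ of one of these intervals, for any of the $s^2$ entries, or within distance $\ell$ of an end of the segment.
The discarded length is at most $6 \ell \cdot 31 s^3 + 2 \ell \leq 188 s^3 \ell$.
Choose $i$ with $h_i = 1$ and label the lines by their intersection with the hyperplane $u_i = 0$.
This change of variables has Jacobian one, and the labels of lines that meet the cube have volume at most two.
Since $\vert H_k \vert \leq 36$, the total discarded volume is at most $36 \cdot 376 s^3 \ell < 1/10$.
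For each remaining point $\bu$ and all $\vert t \vert \leq \ell$, the entries of $\partial_\bh^2 \bPi(\bu + t\bh)$ are at most $\ell^{-2}$ in absolute value.
\end{proof}

\subsection{Sums of squares in an arbitrary basis}
\label{sec:sos}

Let $\bp(\bx)$ be any finite vector of functions, not necessarily polynomial or even continuous.
An $8 \times 8$ SOS matrix in this basis has the form $\bZ(\bx)^\top \bB \bZ(\bx)$, where $\bB \succeq 0$ and $\bZ(\bx) = \bI_8 \otimes \bp(\bx)$.
We now show that a basis in which all the matrices $\bM_\ba$ are nearly SOS must be large.

We do not try to show that $\bZ(\bx)$ is smooth.
By \eqref{eq:family}, it nearly solves a system of linear equations whose coefficients are polynomial in $\bx$.
We keep its value at a single point, and use a resolvent to extend that value to a new, smooth approximate solution.

\begin{proposition}
\label{prop:sos}
Let $\ba \mapsto \bB_\ba \in \bbS^R_+$ be bounded and measurable on $[0,1]^2$, and let $X \subseteq [0,1]^2$ have area at least $1/2$.
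Suppose that for each $\bx \in X$ there are finitely many matrices $\bZ_j \in \bbR^{R \times 8}$, depending on $\bx$, with:
\begin{align}
\bigl\Vert \textstyle\sum_j \bZ_j^\top \bB_\ba \bZ_j - \bM_\ba(\bx) \bigr\Vert \leq \delta^{10} \quad \forall \ba \in [0,1]^2 .
\label{eq:sos}
\end{align}
Then $R = \Omega(\delta^{-1/8})$.
\end{proposition}

\begin{proof}
We may assume $\delta \leq 1/2$.
All integrals are over $[0,1]^2$.
For almost every $\bb$, the range of $\bB_\bb$ lies in the range of $\int \bB_\bb \, d\bb$.
After restricting to this range, which can only decrease $R$, and applying a congruence, we may assume that $\int \bB_\bb \, d\bb = \bI_R$ and that \eqref{eq:sos} holds for $\ba$ outside a fixed null set.

Define a self-adjoint operator $\bC(\bx)$ on $\bbR^{R \times 8}$ by:
\begin{align}
\langle \bZ, \bC(\bx) \bZ \rangle = \int \Vert \bB_\bb^{1/2} \bZ \bL_\bb(\bx) \Vert_F^2 \, d\bb .
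\end{align}
It is a PSD polynomial matrix of degree at most two and side dimension $8R$.
Let $\bPi(\bx) = (\bI + \delta^{-6} \bC(\bx))^{-1}$.
Diagonalizing $\bC(\bx)$ shows that:
\begin{align}
\bPi \bC \bPi \preceq \delta^6 \bI, \qquad (\bI - \bPi)^2 \preceq \delta^{-6} \bC .
\label{eq:spectral}
\end{align}

We first check that the average in $\bC(\bx)$ controls a typical term for all $\bx$ simultaneously.
Write $\bL_\bb(\bx) = \bL_\bb(\mathbf{0}) + x_1 \bE_1 + x_2 \bE_2$.
Let $\bD_\bb \in \bbS^{24R}_+$ be the matrix of the quadratic form:
\begin{align*}
(\bZ, \bZ', \bZ'') \mapsto \Vert \bB_\bb^{1/2} ( \bZ \bL_\bb(\mathbf{0}) + \bZ' \bE_1 + \bZ'' \bE_2 ) \Vert_F^2 ,
\end{align*}
and let $\bD = \int \bD_\bb \, d\bb$, with pseudoinverse $\bD^+$.
For almost every $\bb$ the range of $\bD_\bb$ lies in that of $\bD$, so $\bD_\bb \preceq \tr(\bD^+ \bD_\bb) \bD$.
Also $\int \tr(\bD^+ \bD_\bb) \, d\bb = \operatorname{rank} \bD \leq 24R$.
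By Markov's inequality, $\bD_\ba \preceq 240 R \, \bD$ for all $\ba$ outside a set of area at most $1/10$.
Evaluating at $(\bZ, x_1 \bZ, x_2 \bZ)$ gives, for such $\ba$:
\begin{align}
\Vert \bB_\ba^{1/2} \bZ \bL_\ba(\bx) \Vert_F^2 \leq 240 R \, \langle \bZ, \bC(\bx) \bZ \rangle \quad \forall \bZ, \bx .
\label{eq:leverage}
\end{align}
Similarly, $\tr \bB_\ba \leq 10 R$ outside a set of area at most $1/10$.
Since $X$ has area at least $1/2$, we can fix a point $\ba \in X$, outside the null set, that has both properties and satisfies the conclusion of Lemma~\ref{lem:resolvent} for $\bPi$.

Let $\bZ_j$ be the matrices given by \eqref{eq:sos} at the point $\bx = \ba$.
Integrating \eqref{eq:sos} over the index of $\bB$, and using $\bM_\bb \bL_\bb = \mathbf{0}$, gives:
\begin{align}
\textstyle\sum_j \Vert \bZ_j \Vert_F^2 = \cO(1),
\qquad
\textstyle\sum_j \langle \bZ_j, \bC(\ba) \bZ_j \rangle = \cO(\delta^{10}).
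\label{eq:Zbounds}
\end{align}
By \eqref{eq:spectral} it follows that $\sum_j \Vert \bZ_j - \bPi(\ba) \bZ_j \Vert_F^2 = \cO(\delta^4)$.
Let $\bG(\bx)$ be the matrix with eight columns obtained by stacking the blocks $\bB_\ba^{1/2} (\bPi(\bx) \bZ_j)$.
By \eqref{eq:family} and \eqref{eq:sos} we have $\sum_j \Vert \bB_\ba^{1/2} \bZ_j \Vert_F^2 \geq 8 \delta^2 - 8 \delta^{10} \geq 4 \delta^2$, and therefore:
\begin{align}
\Vert \bG(\ba) \Vert_F \geq 2 \delta - \cO(R^{1/2} \delta^2).
\label{eq:signal}
\end{align}
On the other hand, \eqref{eq:leverage}, \eqref{eq:spectral} and \eqref{eq:Zbounds} give:
\begin{align}
\Vert \bG(\bx) \bL_\ba(\bx) \Vert_F = \cO(R^{1/2} \delta^3) \quad \forall \bx .
\label{eq:kernel}
\end{align}

Let $\ell$ be as in Lemma~\ref{lem:resolvent} with $s = 8R$.
If $\delta > \ell$, then $R = \Omega(\delta^{-1/3})$ and we are done.
Otherwise consider the affine function $\tilde\bG(\bxi) = \bG(\ba) + \delta \, \partial_{\bxi} \bG(\ba)$.
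Taylor's theorem and Lemma~\ref{lem:resolvent} give:
\begin{align*}
\Vert \bG(\ba + \delta \bxi) - \tilde\bG(\bxi) \Vert_F = \cO(R^{15/2} \delta^2) \quad \forall \bxi \in \Xi .
\end{align*}
Since $\bL_\ba(\ba + \delta \bxi) = \delta \bL(\bxi)$, it follows from \eqref{eq:kernel} that $\Vert \tilde\bG(\bxi) \bL(\bxi) \Vert_F = \cO(R^{15/2} \delta^2)$ on $\Xi$.
Lemma~\ref{lem:syzygy} then gives $\Vert \bG(\ba) \Vert_F = \cO(R^{15/2} \delta^2)$.
Comparing with \eqref{eq:signal}, we obtain $R = \Omega(\delta^{-2/15})$, which implies the claim.
\end{proof}

\section{From general factorizations to sums of squares}
\label{sec:general}

Lemma~\ref{lem:factor} assigns a matrix to each inequality $\by^\top \bQ(\bx) \by \geq 0$, and this matrix can depend on $\by$ in any way.
Proposition~\ref{prop:sos} needs it to be a sum of squares of linear functions of $\by$.
We obtain that structure by composing $\bM_\ba$ with a family of linear maps from $\bbR^{30}$ to $\bbR^8$.

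Define the two boxes:
\begin{align*}
\cX = [0,1]^2 \times [0,1]^{21} \times [0,22]^8,
\qquad
\cY = [0,1]^2 \times [0,1]^{8 \times 21} \times [0,1]^8 .
\end{align*}
For $\alpha = (\bx, \bw, \bz) \in \cX$ and $\beta = (\ba, \bU, \bc) \in \cY$, let:
\begin{align}
\kappa_\delta(\alpha, \beta) = (\bz - \bU \bw - \bc)^\top \bM_\ba(\bx) (\bz - \bU \bw - \bc).
\label{eq:kappa}
\end{align}
All three of our lower bounds come from the following theorem, which we prove in Section~\ref{sec:linearize}.

\begin{theorem}
\label{thm:core}
Let $\eps \in (0, 1]$ and $\delta = \eps^{1/66}$.
Suppose $\bA : \cX \to \bbS^R_+$ and $\bB : \cY \to \bbS^R_+$ are arbitrary maps with:
\begin{align}
\vert \langle \bA(\alpha), \bB(\beta) \rangle - \kappa_\delta(\alpha, \beta) \vert \leq \eps \quad \forall \alpha \in \cX, \ \beta \in \cY .
\label{eq:core}
\end{align}
Then $R = \Omega(\eps^{-1/528})$.
\end{theorem}

\subsection{Smoothing by averages}
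\label{sec:smoothing}

The function \eqref{eq:kappa} is constant on each affine space $\bz - \bU \bw = \bc'$, so averaging over such a space adds no error.
These averages are smooth for most $\bU$.
This is the classical smoothing property of the Radon transform \cite{Natterer}.
We include the proof to show that the constant does not depend on $R$.

\begin{lemma}
\label{lem:radon}
Let $\bA : [0,1]^{21} \times \bbR^8 \to \bbS^R$ be measurable, with $\Vert \bA(\bw, \bz) \Vert_F \leq 1$, and zero for $\bz \notin [0,22]^8$.
Define:
\begin{align}
\bF_\bU(\bc) = \int_{[0,1]^{21}} \bA(\bw, \bU \bw + \bc) \, d\bw .
\end{align}
There is a function $N$ on $[0,1]^{8 \times 21}$ with $\int N(\bU)^2 \, d\bU = \cO(1)$ and the following property.
Whenever $N(\bU)$ is finite, $\bF_\bU$ agrees almost everywhere with a $C^6$ function whose partial derivatives of orders zero to six have Frobenius norm at most $N(\bU)$.
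\end{lemma}

\begin{proof}
Let a hat denote the Fourier transform in the variable in $\bbR^8$. Then:
\begin{align*}
\hat\bF_\bU(\bxi) = \int_{[0,1]^{21}} e^{\mathrm{i} (\bU^\top \bxi)^\top \bw} \hat\bA(\bw, \bxi) \, d\bw .
\end{align*}
Write $\sigma(\bxi) = \int \Vert \hat\bA(\bw, \bxi) \Vert_F^2 \, d\bw$.
Then $\Vert \hat\bF_\bU(\bxi) \Vert_F^2 \leq \sigma(\bxi)$, and $\int \sigma = \cO(1)$ by Plancherel's theorem.
For uniformly distributed $\bU$ and $\bxi \neq \mathbf{0}$, the $21$ coordinates of $\bU^\top \bxi$ are independent, and each has density at most $1 / \max_i \vert \xi_i \vert$.
Plancherel's theorem in $\bw$ therefore gives:
\begin{align*}
\int \Vert \hat\bF_\bU(\bxi) \Vert_F^2 \, d\bU = \cO( \Vert \bxi \Vert^{-21} \sigma(\bxi) ).
\end{align*}
Together these bounds show that $\iint (1 + \Vert \bxi \Vert)^{21} \Vert \hat\bF_\bU(\bxi) \Vert_F^2 \, d\bxi \, d\bU = \cO(1)$.
Define $N(\bU) = \int (1 + \Vert \bxi \Vert)^6 \Vert \hat\bF_\bU(\bxi) \Vert_F \, d\bxi$.
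Since $(1 + \Vert \bxi \Vert)^{-9}$ is integrable on $\bbR^8$, the Cauchy--Schwarz inequality gives $\int N^2 = \cO(1)$.
Fourier inversion gives the derivative bounds.
\end{proof}

\subsection{Linear factors from a Schur complement}
\label{sec:linearize}

We now differentiate the averaged factor twice.
Lemma~\ref{lem:resolvent} shows that the relevant part of the second derivative is close to a Schur complement term, and this term is a sum of squares.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The function $\kappa_\delta$ is bounded and Lipschitz, with absolute constants.
Partition $\cX$ and $\cY$ by grids of mesh at most $\eps$, and replace $\bA$ and $\bB$ on each cell by one of their values on that cell.
Then \eqref{eq:core} holds with error $\cO(\eps)$, and both maps are measurable and take finitely many values.
By Lemma~\ref{lem:rescale} we may assume that $\tr \bA = \cO(1)$ and $\tr \bB \leq R$.
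Extend $\bA$ by zero for $\bz \notin [0,22]^8$.

Apply Lemma~\ref{lem:radon} to a constant multiple of $\bA(\bx, \cdot, \cdot)$ for each $\bx$.
By Fubini's theorem and Markov's inequality, there are a single $\bU$ and a set $X_0 \subseteq [0,1]^2$ of area at least $3/4$ with the following property.
For $\bx \in X_0$, the function $\bc' \mapsto \int \bA(\bx, \bw, \bU \bw + \bc') \, d\bw$ has a $C^6$ version $\bF_\bx$ whose derivatives up to order six are $\cO(1)$.
We fix this $\bU$.
If $\bc' \in [0,1]^8$, then $\bU \bw + \bc' \in [0,22]^8$ for all $\bw$.
So by averaging and continuity, $\bF_\bx$ is PSD and:
\begin{align}
\langle \bF_\bx(\bc'), \bB(\ba, \bU, \bc) \rangle = (\bc' - \bc)^\top \bM_\ba(\bx) (\bc' - \bc) + \cO(\eps)
\label{eq:averaged}
\end{align}
for all $\bc, \bc' \in [0,1]^8$ and $\ba \in [0,1]^2$.

Let $\tau = \eps^{1/6}$.
On $[0,1]^8$, the function $\bu \mapsto \bF_\bx(\tau \bu)$ is within $\cO(\eps)$ of its Taylor polynomial of degree five at the origin.
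Adding $\cO(\eps) \bI$ to that polynomial gives a polynomial matrix $\bP_\bx$ that is PSD on $[0,1]^8$ and has norm $\cO(1)$ there.
Put:
\begin{align*}
\bS_\bx = \bP_\bx + \eps^{1/2} \bI, \qquad \bPi_\bx = \eps^{1/2} \bS_\bx^{-1} = (\bI + \eps^{-1/2} \bP_\bx)^{-1}.
\end{align*}
Apply Lemma~\ref{lem:resolvent} to each $\bPi_\bx$, noting that there are only finitely many of them.
By Fubini's theorem, there are a single point $\bu \in [0,1]^8$ and a set $X \subseteq X_0$ of area at least $\frac{3}{4} \cdot \frac{9}{10} > \frac12$ such that:
\begin{align}
\Vert \partial_\bh^2 \bPi_\bx(\bu) \Vert = \cO(R^7) \quad \forall \bx \in X, \ \bh \in H_8 .
\label{eq:goodu}
\end{align}
We fix this $\bu$ and define $\bB_\ba = \bB(\ba, \bU, \tau \bu)$.

Fix $\bx \in X$ and drop it from the subscripts.
By \eqref{eq:averaged} and $\tr \bB_\ba \leq R$, the polynomial:
\begin{align*}
\bu' \mapsto \langle \bP(\bu'), \bB_\ba \rangle - \tau^2 (\bu' - \bu)^\top \bM_\ba(\bx) (\bu' - \bu)
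\end{align*}
is $\cO(R \eps)$ on $[0,1]^8$.
Its degree is at most five, so by equivalence of norms its derivatives are also $\cO(R \eps)$ there.
From now on we evaluate $\bP$, $\bS$, $\bPi$ and their derivatives at $\bu$.
For all $\ba$ and all $\bh \in H_8$ we have:
\begin{align}
\langle \bP, \bB_\ba \rangle = \cO(R \eps),
\qquad
\langle \partial_\bh^2 \bP, \bB_\ba \rangle = 2 \tau^2 \bh^\top \bM_\ba(\bx) \bh + \cO(R \eps).
\label{eq:jets}
\end{align}
Differentiating $\bS^{-1}$ twice gives the identity:
\begin{align}
2 (\partial_\bh \bP) \bS^{-1} (\partial_\bh \bP) - \partial_\bh^2 \bP = \eps^{-1/2} \, \bS (\partial_\bh^2 \bPi) \bS .
\label{eq:schur}
\end{align}
Since $\bS^2 \preceq 2 \Vert \bP \Vert \bP + 2 \eps \bI$, the first part of \eqref{eq:jets} gives $\tr(\bS \bB_\ba \bS) = \cO(R \eps)$.
By \eqref{eq:goodu}, the inner product of the right side of \eqref{eq:schur} with $\bB_\ba$ is therefore $\cO(R^8 \eps^{1/2})$.
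Define:
\begin{align*}
\bV(\bh) = \tau^{-1} (\partial_\bh \bP) \bS^{-1/2} \in \bbR^{R \times R},
\end{align*}
which is linear in $\bh$ and does not depend on $\ba$.
Combining \eqref{eq:jets} with \eqref{eq:schur} and dividing by $2 \tau^2 = 2 \eps^{1/3}$ gives:
\begin{align}
\langle \bV(\bh) \bV(\bh)^\top, \bB_\ba \rangle = \bh^\top \bM_\ba(\bx) \bh + \cO(R^8 \eps^{1/6}) \quad \forall \bh \in H_8 .
\label{eq:linear}
\end{align}

For $j \in \iin{1..R}$, define $\bZ_j \in \bbR^{R \times 8}$ by $\bZ_j \bh = \bV(\bh) \be_j$.
The left side of \eqref{eq:linear} equals $\bh^\top (\sum_j \bZ_j^\top \bB_\ba \bZ_j) \bh$.
The values of a quadratic form on $H_8$ determine its matrix by polarization, and $\eps^{1/6} = \delta^{11}$.
Hence, for an absolute constant $c_1$:
\begin{align*}
\bigl\Vert \textstyle\sum_j \bZ_j^\top \bB_\ba \bZ_j - \bM_\ba(\bx) \bigr\Vert \leq c_1 R^8 \delta^{11} \quad \forall \ba \in [0,1]^2 .
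\end{align*}
If $c_1 R^8 \delta > 1$, then $R = \Omega(\delta^{-1/8})$.
Otherwise \eqref{eq:sos} holds, and Proposition~\ref{prop:sos} gives the same bound.
Finally, $\delta^{-1/8} = \eps^{-1/528}$.
\end{proof}

\section{Proofs of the size bounds}
\label{sec:proofs}

For $\alpha = (\bx, \bw, \bz) \in \cX$ and $\beta = (\ba, \bU, \bc) \in \cY$, define:
\begin{align}
\by_\alpha = \begin{bmatrix} \bz \\ \bw \\ 1 \end{bmatrix} \in \bbR^{30},
\qquad
\bT_\beta = \begin{bmatrix} \bI_8 & -\bU & -\bc \end{bmatrix},
\qquad
\bQ_\beta = \bT_\beta^\top \bM_\ba \bT_\beta .
\end{align}
Then $\bQ_\beta$ is a quadratic matrix of side dimension $30$ that is PSD on all of $\bbR^2$.
Its coefficients are $\cO(1)$, and:
\begin{align}
\by_\alpha^\top \bQ_\beta(\bx) \by_\alpha = \kappa_\delta(\alpha, \beta).
\end{align}
In each lower bound below we factor $\kappa_\delta$, for every $\delta \in (0,1]$, with an error bound $\eps'$ that does not depend on $\delta$.
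We then apply Theorem~\ref{thm:core} with $\eps'$ in place of $\eps$.
We assume throughout that $\eps$ is small.

\subsection{Polynomial matrix inequalities}

\begin{proof}[Proof of Theorem~\ref{thm:pmi}]
Suppose $\dim D \leq 1$.
By stratification and Puiseux parametrization \cite{BCR}, $D$ is a finite union of sets $\gamma([-1,1])$, where each $\gamma$ is real analytic on a neighborhood of $[-1,1]$.
By Bernstein's theorem \cite[Theorem 8.2]{Trefethen}, each $\gamma$ is approximated uniformly by polynomial maps $\gamma_k$ of degree $k$, with error $\cO(e^{-ck})$ for some $c > 0$.
So for some $k = \cO(\log(1/\eps))$:
\begin{align*}
\Vert \bQ(\gamma(t)) - \bQ(\gamma_k(t)) \Vert \leq \eps \quad \forall t \in [-1,1], \ \Vert \bQ \Vert_\infty \leq 1 .
\end{align*}
Requiring every $\bQ \circ \gamma_k$ to be PSD on $[-1,1]$ defines an $\eps$-accurate set.
By \eqref{eq:lukacs} it has a formulation of size $\cO(k)$.
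This proves (i).
For the upper bound in (ii), impose \eqref{eq:pmi} at $\cO(\eps^{-n})$ points of $D$ that form a $c\eps$-net, for a small constant $c$.

For the lower bound, suppose $\dim D \geq 2$.
Some projection of $D$ onto two coordinates has nonempty interior, so there is an affine map $\phi : \bbR^n \to \bbR^2$ with $[0,1]^2 \subseteq \phi(D)$.
If $m > 30$, pad $\by_\alpha$ and $\bQ_\beta$ with zeros.
Let $C$ be $\eps$-accurate with a formulation of size $r$.
Then $C' = \{ \bQ \in C : \Vert \bQ \Vert_\infty \leq 1 \}$ has a formulation of size $r + \cO(1)$.
For a small constant $\theta > 0$, the first implication in \eqref{eq:accurate} shows that:
\begin{align*}
\theta \, \bQ_\beta \circ \phi + \eps \bI \in C' \quad \forall \beta \in \cY .
\end{align*}
For each $\alpha = (\bx, \bw, \bz)$ choose $\tilde\bx \in D$ with $\phi(\tilde\bx) = \bx$.
By the second implication in \eqref{eq:accurate}, the affine function:
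\begin{align*}
f_\alpha(\bQ) = \theta^{-1} \by_\alpha^\top (\bQ(\tilde\bx) + \eps \bI) \by_\alpha
\end{align*}
is nonnegative on $C'$.
Its value at the point indexed by $\beta$ is $\kappa_\delta(\alpha, \beta) + \cO(\eps)$.
Lemma~\ref{lem:factor} and Theorem~\ref{thm:core} now give $r + \cO(1) = \Omega(\eps^{-1/528})$.
\end{proof}

\subsection{Constraints in one variable}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Identify a quadratic curve $(\bQ_0(t), \bQ_1(t), \bQ_2(t))$ with the bivariate matrix:
\begin{align*}
\bQ(\bx) = \bQ_0(x_1) + x_2 \bQ_1(x_1) + x_2^2 \bQ_2(x_1).
\end{align*}
The curve satisfies \eqref{eq:curve} with $K = K_\star$ exactly when $\bQ$ is PSD on $[0,1] \times \bbR$, and $\be$ corresponds to $(1 + x_2^2) \bI$.
Every $\bQ_\beta$ has this form and is PSD on this strip.
Given an $\eps$-accurate set $C$, define $C'$ as in the previous proof.
For a small constant $\theta > 0$, it contains the points $\theta \bQ_\beta + \eps \be$.
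The functions:
\begin{align*}
f_\alpha(\bQ) = \theta^{-1} \by_\alpha^\top ( \bQ(\bx) + \eps (1 + x_2^2) \bI ) \by_\alpha
\end{align*}
are nonnegative on $C'$, and their values at these points are $\kappa_\delta(\alpha, \beta) + \cO(\eps)$.
We conclude by Lemma~\ref{lem:factor} and Theorem~\ref{thm:core}.
\end{proof}

\subsection{Separable states}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Write $\zeta = x_1 + \mathrm{i} x_2$, and for $\beta \in \cY$ expand:
\begin{align*}
\bQ_\beta(\bx) = \bN_0 + \vert \zeta \vert^2 \bN_1 + (\zeta \bN_2 + \zeta^2 \bN_3) + (\zeta \bN_2 + \zeta^2 \bN_3)^\ast .
\end{align*}
Here $\bN_0$ and $\bN_1$ are real symmetric, and all four matrices have norm $\cO(1)$.
Let $\theta = \eps^{1/2}$.
For $\bv = (\bv_1, \bv_2) \in \bbC^{30} \times \bbC^{30}$, define:
\begin{align*}
\psi_\beta(\zeta, \bv) = {} & \bv_1^\ast (\bN_0 + \vert \zeta \vert^2 \bN_1) \bv_1 + 2 \re \bigl( \zeta \bv_1^\ast (\bN_2 \bv_1 + \bN_3 \bv_2) \bigr) \\
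& + \theta \Vert \zeta \bv_1 \Vert^2 + \theta^{-1} \Vert \bN_3 (\bv_2 - \zeta \bv_1) \Vert^2 .
\end{align*}
This is a Hermitian form in the vector $(\bv_1, \bv_2, \zeta \bv_1, \zeta \bv_2) = (1, \zeta) \otimes \bv$.
Call its matrix $\bW_\beta$, and note that $\Vert \bW_\beta \Vert = \cO(\theta^{-1})$.
Completing the square gives:
\begin{align*}
\psi_\beta(\zeta, \bv) = \bv_1^\ast \bQ_\beta(\bx) \bv_1 + \Vert \theta^{1/2} \bar\zeta \bv_1 + \theta^{-1/2} \bN_3 (\bv_2 - \zeta \bv_1) \Vert^2 \geq 0 .
\end{align*}
Vectors of the form $(1, \zeta) \otimes \bv$ are dense among product vectors, so $\tr(\bW_\beta \brho) \geq 0$ on $\Sep(2, 60)$.
Hence $f_\beta(\brho) = \tr(\bW_\beta \brho) + \eps \Vert \bW_\beta \Vert$ is nonnegative on $C$.

For $\alpha \in \cX$ let $\bu_\alpha = (1, \zeta) \otimes (\by_\alpha, \zeta \by_\alpha)$.
Then $1 \leq \Vert \bu_\alpha \Vert = \cO(1)$ and $\bu_\alpha^\ast \bW_\beta \bu_\alpha = \kappa_\delta(\alpha, \beta) + \cO(\theta)$.
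Choose $\brho_\alpha \in C$ within trace norm distance $2\eps$ of $\bu_\alpha \bu_\alpha^\ast / \Vert \bu_\alpha \Vert^2$. Then:
\begin{align*}
\Vert \bu_\alpha \Vert^2 f_\beta(\brho_\alpha) = \kappa_\delta(\alpha, \beta) + \cO(\theta + \eps / \theta) = \kappa_\delta(\alpha, \beta) + \cO(\eps^{1/2}).
\end{align*}
Apply Lemma~\ref{lem:factor}, and multiply the matrix assigned to $\brho_\alpha$ by $\Vert \bu_\alpha \Vert^2$.
This factors $\kappa_\delta$ with error $\cO(\eps^{1/2})$, so Theorem~\ref{thm:core} gives size $\Omega(\eps^{-1/1056})$.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

The exact SOS formulation of a univariate matrix inequality relies on having one variable and a cone described without auxiliary variables.
If we allow a second variable, or a projection in the description of the cone, then there are constraints for which every SDP formulation has size exponential in the number of digits of accuracy.
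A different basis, a different hierarchy or more auxiliary variables can only change the exponent.

We have not determined that exponent.
On the square it lies between $1/528$ and $1/2$.
Nor have we found the smallest side dimension for which Theorem~\ref{thm:pmi} holds.
Side dimension eight is enough for SOS formulations in an arbitrary basis, by Proposition~\ref{prop:sos}, and the other $22$ coordinates are used only for the reduction in Section~\ref{sec:general}.
In particular, our argument does not decide whether scalar, second order cone or $\ell_1$-norm constraints in two variables admit formulations of polylogarithmic size.

\end{document}
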